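\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hilb}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\op}{\operatorname}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}

\title{On the Tits alternative for measure preserving homeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group of area preserving homeomorphisms of the sphere, or of Hamiltonian homeomorphisms of any closed oriented surface, contains a non-abelian free group or is residually finite. There is a version for an arbitrary invariant measure. It implies that Thompson's group $F$ has no faithful area preserving action by homeomorphisms on a compact surface, and it applies to all amenable groups of homeomorphisms of the sphere. The proof uses representations preserving a Hermitian form with finitely many positive squares.
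\end{abstract}

\section{Introduction}

By a theorem of Tits \cite{Ti}, a subgroup of $\op{GL}(n,\C)$ either contains the free group $F_2$ or is virtually solvable. It is natural to ask how much of this survives for transformation groups. A group of circle homeomorphisms contains $F_2$ or preserves a probability measure \cite{Mar}, but the algebraic alternative fails badly. Indeed, Thompson's group $F$ does not contain $F_2$ \cite{BrSq}, its commutator subgroup is infinite and simple \cite{CFP}, and it acts faithfully on the circle by smooth diffeomorphisms \cite{GhSe}.

Franks and Handel \cite{FrHa2} raised the question for area preserving maps of surfaces. They conjectured the alternative for real analytic diffeomorphisms, and proved it in genus zero for the analytic groups containing an element of infinite order with zero entropy and at least three periodic points. Other algebraic obstructions to measure preserving actions on surfaces come from distortion \cite{FrHa1}, bounded exponent \cite{HKR} and property (T) \cite{LeMi}. All these results assume some differentiability.

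In this paper we prove an alternative for homeomorphisms, in every genus and with no dynamical assumption on the elements: a group without free subgroups is \emph{residually} virtually solvable. In particular, the counterexample on the circle has no conservative counterpart on surfaces.

\subsection{The groups}

Let $\Sigma$ be a closed connected oriented surface of genus $\gamma$, and $\mu$ a Borel probability measure on $\Sigma$ without atoms. The support of $\mu$ is arbitrary.

A non-separating oriented simple closed curve $C$ determines an infinite cyclic cover of $\Sigma$, with lifted measure $\tilde\mu$. Let $X$ be the half of this cover bounded by a lift of $C$. If $g$ is a homeomorphism preserving $\mu$ and isotopic to the identity, we choose a lift $\tilde g$ and set
\begin{gather}\label{eq:flux}
\op{Flux}_C(g)=\int (1_{\tilde g(X)}-1_X)\,d\tilde\mu \ \in \R/\Z .
\end{gather}
This does not depend on the lift, and it is additive in $g$. It is the mass flow of \cite{Fa}, reduced modulo $\Z$.

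We denote by $\G(\Sigma,\mu)$ the common kernel of the morphisms $\op{Flux}_C$. On the sphere, it consists of all the homeomorphisms preserving $\mu$ and the orientation. When $\mu$ is given by an area form, it contains the Hamiltonian diffeomorphisms and the homeomorphisms which are uniform limits of them, called Hamiltonian homeomorphisms.

\subsection{The alternative}

\begin{theo}\label{theo:main}
Let $\Gamma$ be a subgroup of $\G(\Sigma,\mu)$ which does not contain $F_2$, and assume that $g\in\Gamma$ moves some point of $\op{supp}\mu$. Then $g$ has a non-trivial image in a virtually solvable quotient of $\Gamma$. If $\Gamma$ is finitely generated, $g$ has a non-trivial image in a finite quotient of $\Gamma$.
\end{theo}

\begin{cor}\label{cor:area}
Let $\Gamma$ be a group of area preserving homeomorphisms of the sphere, or of Hamiltonian homeomorphisms of $\Sigma$. If $\Gamma$ does not contain $F_2$, it is residually virtually solvable. If moreover it is finitely generated, it is residually finite.
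\end{cor}

For instance, the solvable group $(\Z\wr\Z)\wr\Z$, which is not residually finite \cite{Gru}, has no faithful area preserving action on the sphere. Note that our conclusion is only residual. It does not give the virtual solvability conjectured in \cite{FrHa2} for analytic groups.

In the next statement there is no condition on the flux or on the measure, and the surface may have a boundary or be non-orientable.

\begin{cor}\label{cor:simple}
Let $\Gamma$ be an infinite simple group not containing $F_2$, acting by homeomorphisms on a compact connected surface. Then $\Gamma$ fixes pointwise the support of every invariant probability measure. In particular, any area preserving action of Thompson's group $F$ on such a surface factors through its abelianization.
\end{cor}

For amenable groups, no invariant measure has to be assumed.

\begin{cor}\label{cor:amenable}
Let $\Gamma$ be a finitely generated amenable group of homeomorphisms of the sphere. Then the intersection of the finite index subgroups of $\Gamma$ fixes pointwise every minimal set. In particular, if $\Gamma$ acts faithfully on some minimal set, it is residually finite.
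\end{cor}

\subsection{Representations of finite index}

The \emph{index} of a Hermitian form $Q$ is the maximal dimension of a subspace on which it is positive definite. A \emph{Pontryagin space} of index $p$ is a Hilbert space $\Hilb=\C^p\oplus\Hilb_-$ with the form $Q(x+y)=\|x\|^2-\|y\|^2$. Here and below $Q(v)=Q(v,v)$. We write $\op{U}(\Hilb)$ for the group of bounded invertible operators preserving $Q$, and $\op{PU}(\Hilb)$ for its quotient by $\op{U}(1)$. Theorem \ref{theo:main} follows from the next two results.

\begin{theo}\label{theo:rep}
For any integer $k\geqslant2$, there exist a Pontryagin space $\Hilb_k$ of index $k+\gamma-1$ and a morphism
$$\rho_k:\G(\Sigma,\mu)\rightarrow\op{PU}(\Hilb_k),\qquad g\mapsto[U_g],$$
with the following property. If $D$ is a closed disc such that $\mu(\partial D)=0$, $1<k\mu(D)<2$ and $g(D)\cap D=\emptyset$, then there is $v\in\Hilb_k$ with $Q(v)>0$ and $Q(U_gv,v)=0$.
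\end{theo}

\begin{theo}\label{theo:free}
Let $\Hilb$ be a Pontryagin space of index $p$ and $\Gamma$ a subgroup of $\op{U}(\Hilb)$ not containing $F_2$. Then a finite index subgroup of $\Gamma$ preserves a $p$-dimensional subspace on which $Q\geqslant0$.
\end{theo}

The space $\Hilb_k$ is built from graphs in $\Sigma$, with coefficients in a line bundle whose holonomy around a region $R$ is $\exp(2\pi ik\mu(R))$. For an area form, this is the $k$th power of a prequantum bundle. For a fixed graph, $Q$ is the form studied by Deligne and Mostow \cite{DeMo}. Its index remains bounded when the graph is refined, and this bound is what allows us to transport cycles by homeomorphisms.

Let us mention some related ideas. Signatures of braids were applied to area preserving maps by Gambaudo and Ghys \cite{GaGh}. Cantat \cite{Ca} proved the Tits alternative for the plane Cremona group by using a form of index one in infinite dimension. Theorem \ref{theo:free} goes back to Naimark \cite{Na} for abelian groups. Related fixed point theorems for amenable groups are in \cite{CaLy}, \cite{Du}.

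\subsection{Structure of the article}

Section \ref{sec:cycles} introduces the twisted cycles and their Hermitian form. Theorem \ref{theo:rep} is proved in Section \ref{sec:rho}, the main step being Lemma \ref{lem:key}. Section \ref{sec:free}, which is independent of the surface, contains the proof of Theorem \ref{theo:free}. We conclude in Section \ref{sec:conclusion}.

\section{Twisted cycles}\label{sec:cycles}

\subsection{Hermitian forms of finite index}

Let $Q$ be a possibly degenerate Hermitian form of index $p<\infty$ on a vector space $V$, linear in the first variable. Let $P$ be a positive definite subspace of dimension $p$, with a $Q$-orthonormal basis $(e_i)$. Then $V=P\oplus P^\perp$ and $Q\leqslant0$ on $P^\perp$. So
\begin{gather}\label{eq:norm}
\|v\|_P^2=2\sum_i|Q(v,e_i)|^2-Q(v)
\end{gather}
is a Hilbertian seminorm, and $|Q(v,w)|\leqslant\|v\|_P\|w\|_P$. If $(P',(e'_j))$ is another choice, we deduce that
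\begin{gather}\label{eq:equiv}
\|v\|^2_P\leqslant\Bigl(1+4\sum_{i,j}|Q(e_i,e'_j)|^2\Bigr)\|v\|^2_{P'} .
\end{gather}
The separated completion of $V$ is thus independent of $P$. It is a Pontryagin space of index $p$.

In a Pontryagin space, a non-zero vector with $Q(v)\geqslant0$ has a non-zero component in $P$. Hence a subspace which is \emph{non-negative}, meaning that $Q\geqslant0$ on it, has dimension at most $p$. This applies in particular to the \emph{isotropic} subspaces, on which $Q=0$.

\subsection{Graphs and holonomy}

We fix $k\geqslant2$, set $p=k+\gamma-1$, and choose a metric of constant curvature on $\Sigma$. By a \emph{graph} we mean a finite graph embedded in $\Sigma$, without isolated vertices, with piecewise geodesic edges, and \emph{of $\mu$-measure zero}. We allow subdivision of edges, so that a union of two graphs is a graph.

Any topologically embedded finite graph can be made piecewise geodesic by a homeomorphism arbitrarily close to the identity. It can then be made of measure zero in the same way. Indeed, if the vertices and break points are perturbed at random with a smooth density, each point of $\Sigma$ lies on the result with probability zero, and Fubini's theorem applies. Recall also that, $\mu$ having no atoms, sets of small diameter have uniformly small measure.

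Consider the abelian group of integral $1$-chains carried by graphs. On the subgroup of boundaries, set
$$\chi(\partial S)=\exp\Bigl(2\pi ik\int S\,d\mu\Bigr),$$
where the $2$-chain $S$ is viewed as an integer valued function. This is well defined because $k\mu(\Sigma)\in\Z$. Since $\op{U}(1)$ is divisible, $\chi$ extends to a character of the whole group of chains. We fix such an extension. It defines on each graph a unitary local system of rank one, whose parallel transport along an oriented edge $e$ is the multiplication by $\chi(e)$.

A \emph{cycle} of a graph $G$ is a complex function $c$ on the oriented edges such that
\begin{gather}\label{eq:cycle}
c(\bar e)=-\chi(e)c(e),\qquad \sum_{e\text{ starting at }x}c(e)=0\quad\text{for each vertex }x,
\end{gather}
where $\bar e$ is $e$ reversed. The space $Z(G)$ of cycles is the first homology of $G$ with coefficients in the local system. If $G$ is connected and $\chi$ is non-trivial on some closed path of $G$, the homology vanishes in degree zero. In this case the vertex equations in \eqref{eq:cycle} are independent, so
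\begin{gather}\label{eq:dim}
\dim Z(G)=\#\{\text{edges}\}-\#\{\text{vertices}\},
\end{gather}
and $Z(G)$ varies continuously under small changes of the numbers $\chi(e)$.

The local system extends to a regular neighbourhood of $G$, which is an oriented surface. Its twisted intersection form, multiplied by $\pm i$, is a Hermitian form $Q$ on $Z(G)$. Explicitly,
\begin{gather}\label{eq:Q}
Q(c,d)=\pm\frac i2\sum_x\sum_{j<l}\Bigl(c(e_j)\overline{d(e_l)}-c(e_l)\overline{d(e_j)}\Bigr),
\end{gather}
where $e_1,e_2,\ldots$ are the edges starting at $x$, in their cyclic order. These forms are compatible with the inclusions $Z(G)\subset Z(G')$ for $G\subset G'$. So they define a Hermitian form on
$$V=\bigcup_GZ(G).$$
Cycles with disjoint supports are orthogonal. If two supports meet only at one transverse crossing of two edges, $|Q(c,d)|$ is the product of the moduli of the two coefficients.

We choose the sign in \eqref{eq:Q} so that the following classical formula holds.

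\begin{prop}\label{prop:signature}
On a closed oriented surface of genus $\gamma$ with $N\geqslant1$ points removed, consider a unitary local system of rank one. Assume its monodromies around the punctures are $e^{2\pi i\al_j}$ with $0<\al_j<1$, and set $s=\sum\al_j$. Then $Q$ is non-degenerate on the first homology, with signature
$$(s+\gamma-1,\ N-s+\gamma-1).$$
\end{prop}

For the sphere this is in \cite[Section 2]{DeMo}, and the proof is the same in every genus, cf.\ \cite{Ve}. By Riemann-Roch, the square integrable twisted $1$-forms which are holomorphic, respectively antiholomorphic, form spaces of the two indicated dimensions. These spaces are orthogonal and definite of opposite signs for $i\int a\wedge\bar b$, and the dimensions add up to the dimension $N+2\gamma-2$ of the cohomology.

Call $G$ \emph{cellular} if its faces are open discs, and define the \emph{weight} of a face $R$ as $k\mu(R)$. The weights add up to $k$.

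\begin{lemma}\label{lem:index}
The index of $Q$ on $V$ is at most $p$.
\end{lemma}

\begin{proof}
By adding the $1$-skeleton of a fine enough triangulation, any graph is enlarged to a cellular graph $G$ whose weights are smaller than $1$. The local system extends over the faces of weight zero. So the form on $Z(G)$ is pulled back from the homology of $\Sigma$ punctured once in each of the other faces. We apply Proposition \ref{prop:signature} with $s=k$.
\end{proof}

\subsection{Regular graphs}

We say that $G$ is \emph{regular} if it is cellular and trivalent, the three faces at each vertex are distinct, all the weights belong to $(0,1)$, and there are at least $k+2$ faces. By Proposition \ref{prop:signature}, $Z(G)$ is then non-degenerate, has index $p$, and contains negative vectors. By Lemma \ref{lem:index}, $Q\leqslant0$ on the orthogonal of $Z(G)$ in $V$.

\begin{lemma}\label{lem:exist}
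Regular graphs exist. Moreover, let $D$ be a closed disc with $\mu(\partial D)=0$ and $1<k\mu(D)<2$. Then there is a regular graph having a connected subgraph $H$, contained in any prescribed neighbourhood of $D$, such that $\chi$ is non-trivial on a closed path of $H$ and $Z(H)$ contains a positive vector.
\end{lemma}

\begin{proof}
Start from the cell decomposition dual to a simplicial triangulation with $N\geqslant k+2$ vertices. The union of two adjacent closed faces $R_1,R_2$ is a disc, and after applying a homeomorphism we may assume it is $D$. Set $t_1=t_2=\mu(D)/2$ and $t_j=(1-\mu(D))/(N-2)$ for $j\geqslant3$. Then $0<kt_j<1$ for all $j$.

Let $\Omega$ be one of the two connected open sets $\op{int}D$ and $\Sigma\setminus D$. By shrinking slightly the triangles of a fine triangulation with skeleton of measure zero, we find in $\Omega$ finitely many disjoint closed discs of arbitrarily small measure, covering $\Omega$ up to an arbitrarily small measure. Distribute them into groups indexed by the faces $R_j$ lying in $\Omega$, the $j$th group having measure close to $t_j$. Using a homeomorphism supported in $\Omega$, move the decomposition so that the $j$th group lies in the interior of the $j$th face.

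Finally, make the $1$-skeleton piecewise geodesic and of measure zero by a small perturbation. The weights $\al_j$ are close to $kt_j$, so the graph is regular. Without $D$, the same construction works with $\Omega=\Sigma$ and $t_j=1/N$.

Let $H=\partial R_1\cup\partial R_2$. Its regular neighbourhood is a sphere with three holes, with exponents $\al_1$, $\al_2$ and $2-\al_1-\al_2$, all in $(0,1)$. By Proposition \ref{prop:signature}, the signature of $Z(H)$ is $(1,0)$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $G$ be regular. An endomorphism $T$ of $Z(G)$ which preserves the subspace $\{c(e)=0\}$ for each edge $e$ is a scalar.
\end{lemma}

\begin{proof}
Let $\ell_e$ be the linear form $c\mapsto c(e)$. By assumption, $\ell_e\circ T=\la_e\ell_e$ for some $\la_e\in\C$. Let $e_1,e_2,e_3$ be the edges starting at a vertex. Deleting $e_1$ and $e_2$ merges three distinct faces. The remaining graph is thus connected, and it contains the boundary of a fourth face, on which $\chi\neq1$. By \eqref{eq:dim}, the dimension of the space of cycles drops by two. Hence $\ell_{e_1}$ and $\ell_{e_2}$ are independent.

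Since $\ell_{e_1}+\ell_{e_2}+\ell_{e_3}=0$, the three numbers $\la_{e_j}$ are equal. The graph being connected, all the $\la_e$ are equal. The $\ell_e$ span the dual of $Z(G)$, which concludes the proof.
\end{proof}

We define $\Hilb_k$ as the separated completion of the subspace of $V$ spanned by the $Z(G)$ with $G$ regular. It is a Pontryagin space of index $p$, in which each of these $Z(G)$ embeds. Observe that
\begin{gather}\label{eq:nonorth}
\text{for $G$, $G'$ regular, $Z(G)$ and $Z(G')$ are not orthogonal,}
\end{gather}
because each of them contains a positive definite subspace of dimension $p\geqslant1$.

\section{The morphism $\rho_k:\G(\Sigma,\mu)\rightarrow\op{PU}(\Hilb_k)$}\label{sec:rho}

The image of a graph by $g\in\G(\Sigma,\mu)$ is in general not piecewise geodesic, and it may cross another graph infinitely many times. So we approximate $g$ by homeomorphisms, which need not preserve $\mu$, and prove that the transported cycles converge.

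\subsection{Approximations}

Let $G$ be a graph. An \emph{approximation of $g$ on $G$} is a sequence $(f_n,J_n)$ with the following properties. The $f_n$ are homeomorphisms converging uniformly to $g$, each $f_n(G)$ is a graph, and $J_n:Z(G)\rightarrow Z(f_n(G))$ is linear. Furthermore, there are numbers $u_n(x)\in\op{U}(1)$, indexed by the vertices, such that for each edge $e$ from $x$ to $y$ and each $c\in Z(G)$,
\begin{gather}
u_n(y)^{-1}\chi(f_n(e))\,u_n(x)\rightarrow\chi(e),\label{eq:app1}\\
u_n(x)^{-1}(J_nc)(f_n(e))\rightarrow c(e).\label{eq:app2}
\end{gather}
By \eqref{eq:Q}, this implies $Q(J_nc,J_nd)\rightarrow Q(c,d)$. We may multiply each $J_n$ by an element of $\op{U}(1)$ and still have an approximation.

\begin{lemma}\label{lem:approx}
Let $G$ be a connected graph and $f_n$ homeomorphisms converging uniformly to $g\in\G(\Sigma,\mu)$, such that the $f_n(G)$ are graphs. Then \eqref{eq:app1} holds for some $u_n$. For any such $u_n$, and any connected subgraph $H$ with a closed path on which $\chi\neq1$, there are linear maps $Z(H)\rightarrow Z(f_n(H))$ satisfying \eqref{eq:app2}.
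\end{lemma}

\begin{proof}
We claim that $\chi(f_n(C))\rightarrow\chi(C)$ for each simple closed curve $C\subset G$. If $C$ bounds a subsurface $S$, then $1_{f_n(S)}\rightarrow1_{g(S)}$ outside the null set $g(C)$. So $\mu(f_n(S))\rightarrow\mu(S)$, as required. If $C$ is non-separating, use the notation of \eqref{eq:flux} and choose lifts $\tilde f_n\rightarrow\tilde g$. The compactly supported $2$-chain $1_{\tilde f_n(X)}-1_X$ projects to a chain with boundary $f_n(C)-C$. By dominated convergence,
$$\frac{\chi(f_n(C))}{\chi(C)}=\exp\Bigl(2\pi ik\int(1_{\tilde f_n(X)}-1_X)\,d\tilde\mu\Bigr)\rightarrow e^{2\pi ik\op{Flux}_C(g)}=1 .$$
Now choose $u_n$ so that \eqref{eq:app1} is an equality on the edges of a spanning tree. By the claim, \eqref{eq:app1} holds for the other edges. The last assertion is the continuity of $Z(H)$ noted after \eqref{eq:dim}.
\end{proof}

In particular, approximations exist on any regular graph $G$. The weights of $f_n(G)$ converge to those of $G$. So for large $n$, the graph $f_n(G)$ is regular and $J_n$ is an isomorphism.

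\subsection{Comparison of two approximations}

\begin{lemma}\label{lem:key}
Let $(f_n,J_n)$ and $(f'_n,J'_n)$ be two approximations of $g$ on a regular graph $G$. Then there are $\la_n\in\op{U}(1)$ such that
$$Q(J'_nc,J_nd)-\la_nQ(c,d)\rightarrow0,\qquad\forall\, c,d\in Z(G).$$
\end{lemma}

\begin{proof}
Fix a norm $|\cdot|$ on $Z(G)$. For large $n$, write
$$J'_nc=J_nT_nc+r_n(c),$$
where $T_n$ is an endomorphism of $Z(G)$ and $r_n(c)$ is orthogonal to $Z(f_n(G))$. Set $m_n=1+|T_n|$. Since $Q\leqslant0$ on the orthogonal of $Z(f_n(G))$, we have
\begin{gather}\label{eq:rest}
0\leqslant-Q(r_n(c))=Q(J_nT_nc)-Q(J'_nc)\leqslant Cm_n^2|c|^2 ,
\end{gather}
with $C$ independent of $n$ and $c$. It suffices to show that $(T_n)$ is bounded and that its limit points are scalars of modulus one.

\medskip
\noindent\emph{A test cycle.} Fix an edge $e$, and let $R,R'$ be the two faces adjacent to it. Let $K$ be a graph shaped like a dumbbell: two circles bounding discs in $R$ and $R'$, and a bar joining them which crosses $e$ once and meets $G$ nowhere else. The two discs can be chosen to fill $R$ and $R'$ up to an arbitrarily small measure. For fixed $K$ and large $n$, the set $f_n(K)$ is disjoint from $f'_n(e')$ for every edge $e'$ other than $e$, because $f_n$ and $f'_n$ have the same limit.

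Let the discs increase slowly enough with $n$, and put $f_n(K)$ in general position. We obtain graphs $K_n$ such that
\begin{enumerate}
\item $K_n$ is a dumbbell placed as above with respect to $f_n(G)$ and $f_n(e)$;
\item $K_n$ is disjoint from $f'_n(e')$ for every edge $e'$ other than $e$;
\item the two faces of $f_n(G)\cup K_n$ lying between the circles and $f_n(G)$, which we call collars, have weights tending to $0$.
\end{enumerate}
For large $n$, $\chi\neq1$ on both circles. So $Z(K_n)$ is a line, spanned by a cycle $t_n$ whose coefficient on the bar has modulus one. Let $s_n$ be the component of $t_n$ orthogonal to $Z(f_n(G))$. We claim that
\begin{gather}\label{eq:s}
Q(s_n)\rightarrow0 .
\end{gather}
Indeed, the graphs $f_n(G)\cup K_n$ have the same combinatorial type and the same cyclic orders as $G\cup K$. Their holonomies converge to those of a local system on $G\cup K$ which is the given one on $G$ and is trivial around the two collars. After a change of trivialisation at the vertices, the transports along the edges converge too. So do the subspaces $Z(f_n(G))$, $Z(K_n)$ and the form \eqref{eq:Q}. Since $Z(G)$ is non-degenerate, $Q(s_n)$ tends to the corresponding number $Q(s)$ for the limit system.

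The limit system extends over the collars. The surface obtained by filling them in a regular neighbourhood of $G\cup K$ retracts by deformation onto $G$. In this surface, the dumbbell cycle $t$ is therefore homologous to some $z\in Z(G)$. Hence $t-z$ is orthogonal to all the cycles of $G\cup K$. So $s=t-z$ and $Q(s)=0$, which proves \eqref{eq:s}.

\medskip
\noindent\emph{The limits of $T_n$.} Let $c\in Z(G)$ with $c(e)=0$. The form $\ell_e$ being non-zero, by \eqref{eq:app2} there are $c_n\rightarrow c$ such that $J'_nc_n$ vanishes on $f'_n(e)$. By the second property of $K_n$,
$$0=Q(J'_nc_n,t_n)=Q(J_nT_nc_n,t_n)+Q(r_n(c_n),s_n).$$
The last term is $o(m_n)$ by \eqref{eq:rest}, \eqref{eq:s} and the Cauchy-Schwarz inequality for $-Q$ on the orthogonal of $Z(f_n(G))$. The other term has modulus $|(J_nT_nc_n)(f_n(e))|$. Therefore $(T_nc)(e)=o(m_n)$. This holds for every edge $e$, so by Lemma \ref{lem:scalar} each limit point of $T_n/m_n$ is a scalar.

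Suppose $m_n\rightarrow\infty$ along a subsequence. Then we get a limit point $\la$ with $|\la|=1$. Dividing \eqref{eq:rest} by $m_n^2$ gives $Q(c)\geqslant0$ for all $c\in Z(G)$, which is false. So $(T_n)$ is bounded. If $\la$ is a limit point of $(T_n)$, then \eqref{eq:rest} gives $(|\la|^2-1)Q(c)\geqslant0$ for all $c$. As $Q$ takes both signs on $Z(G)$, we conclude that $|\la|=1$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $g\in\G(\Sigma,\mu)$ and let $G$ be regular. There is a linear map $U_{g,G}:Z(G)\rightarrow\Hilb_k$ preserving $Q$, unique up to a factor in $\op{U}(1)$, such that for every approximation of $g$ on $G$,
$$\min_{\la\in\op{U}(1)}\|J_n-\la U_{g,G}\|\rightarrow0 .$$
\end{prop}

\begin{proof}
Let $P\subset Z(G)$ be positive definite of dimension $p$, and set $P_n=J_n(P)$. Lemma \ref{lem:key} applies to any two subsequences of a given approximation. Hence the forms $Q(J_n\cdot,J_m\cdot)$ are uniformly bounded for large $m,n$. By \eqref{eq:equiv}, the norms $\|\cdot\|_{P_n}$ are uniformly equivalent to the norm of $\Hilb_k$.

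Consider a second approximation, and set $v_n=J'_nc-\la_nJ_nc$. By Lemma \ref{lem:key}, $Q(v_n)\rightarrow0$ and $Q(v_n,J_nd)\rightarrow0$ for each $d$. By \eqref{eq:norm}, $\|v_n\|_{P_n}\rightarrow0$. So $\|J'_n-\la_nJ_n\|\rightarrow0$. Applied to pairs of subsequences, this shows that $(J_n)$ is a Cauchy sequence in the complete metric space $\op{Hom}(Z(G),\Hilb_k)/\op{U}(1)$. It also shows that the limit does not depend on the approximation.
\end{proof}

\subsection{Proof of Theorem \ref{theo:rep}}

\emph{The operator $U_g$.} Let $G_0,G_1,G_2$ be regular graphs, and apply Lemma \ref{lem:approx} to a connected graph containing them. We get approximations $(f_n,J^i_n)$ on $G_i$ with the same $f_n$ and $u_n$. By \eqref{eq:Q}, $Q(J^i_nc,J^j_nd)\rightarrow Q(c,d)$. Passing to a subsequence, we see that the factors in $\op{U}(1)$ can be chosen so that
\begin{gather}\label{eq:glue}
Q(U_{g,G_i}c,U_{g,G_j}d)=Q(c,d),\qquad c\in Z(G_i),\ d\in Z(G_j).
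\end{gather}
Fix $G_0$ and $U_{g,G_0}$. By \eqref{eq:nonorth}, for each regular $G$ there is exactly one choice of $U_{g,G}$ satisfying \eqref{eq:glue} for the pair $(G,G_0)$. With these choices, \eqref{eq:glue} holds for all pairs.

Let $P\subset Z(G_0)$ be positive definite of dimension $p$ and let $P'=U_{g,G_0}(P)$. By \eqref{eq:norm} and \eqref{eq:glue}, for any finite family of regular graphs and any $c_j\in Z(G_j)$,
$$\Bigl\|\sum U_{g,G_j}c_j\Bigr\|_{P'}=\Bigl\|\sum c_j\Bigr\|_P .$$
So the maps $U_{g,G}$ are the restrictions of a bounded operator $U_g$ of $\Hilb_k$. It preserves $Q$ and is determined by $g$ up to a factor in $\op{U}(1)$. Clearly $U_{\op{id}}$ is a scalar.

\medskip
\noindent\emph{The morphism equation.} Let $g,h\in\G(\Sigma,\mu)$ and let $G$ be regular. Choose an approximation $(h_n,J_n)$ of $h$ on $G$ such that $J_n\rightarrow U_h$ on $Z(G)$. For each large $n$, the graph $h_n(G)$ is regular. Take an approximation of $g$ on $h_n(G)$ whose linear maps converge to the restriction of $U_g$, and select a term $(g_n,I_n)$ of it. If this term is far enough in the sequence, then $(g_nh_n,I_nJ_n)$ is an approximation of $gh$ on $G$, and $\|(I_n-U_g)J_n\|\leqslant1/n$.

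By Proposition \ref{prop:limit}, $U_gU_h=\la_GU_{gh}$ on $Z(G)$ for some $\la_G\in\op{U}(1)$. Both operators preserve $Q$, so $\la_G$ does not depend on $G$, by \eqref{eq:nonorth}. Consequently the $U_g$ are invertible, and $\rho_k(g)=[U_g]$ is a morphism.

\medskip
\noindent\emph{Displaced discs.} Let $D$ be as in the theorem. By Lemma \ref{lem:exist}, we have a regular graph $G$, a subgraph $H$ with $g(H)\cap H=\emptyset$, and $v\in Z(H)$ with $Q(v)>0$. By Lemma \ref{lem:approx}, applied to $H$ and to $G$, there is an approximation of $g$ on $G$ such that $J_nv\in Z(f_n(H))$. For large $n$, $f_n(H)$ is disjoint from $H$, so $Q(J_nv,v)=0$. In the limit, $Q(U_gv,v)=0$. \qed

\section{Proof of Theorem \ref{theo:free}}\label{sec:free}

We argue by induction on $p$, the case $p=0$ being trivial. It is enough to prove:
\begin{quote}
$(*)$ some finite index subgroup of $\Gamma$ preserves a non-zero non-negative subspace $W$.
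\end{quote}
Indeed, replacing $W$ by $W\cap W^\perp$ if the latter is not zero, we may assume that $W$ is positive definite or isotropic. Then $W^\perp/(W\cap W^\perp)$ is a Pontryagin space of index $p-\dim W$. The group induced on it does not contain $F_2$, since free subgroups lift. The induction hypothesis gives a subspace of this quotient, and the sum of its preimage with $W$ has the required properties.

Assume first that $\Gamma$ is bounded. A bounded group of operators preserving a non-degenerate form of finite index preserves an equivalent Hilbert product \cite{OST}. For this product, $Q$ is represented by a self-adjoint operator commuting with $\Gamma$. Its positive spectral subspace gives $(*)$.

From now on, we assume that $\Gamma$ is unbounded and that $(*)$ fails, and we construct a free subgroup. As in finite dimension \cite{Ti}, \cite{AMS}, we use limits of rescaled elements.

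\subsection*{Limit operators}

Fix a non-principal ultrafilter on $\mathbb N$. Limits and the words ``almost all $n$'' refer to it. Let $\Hilb^*$ be the ultrapower of $\Hilb$, that is the space of bounded sequences modulo those tending to zero in norm. It is a Pontryagin space of index $p$, on which $\Gamma$ acts diagonally.

\begin{lemma}\label{lem:spread}
Let $A\neq0$ be an isotropic subspace of $\Hilb^*$. There is no finite family of isotropic subspaces such that each translate $hA$, $h\in\Gamma$, is contained in one of them.
\end{lemma}

\begin{proof}
Otherwise, the translates span a finite dimensional space. The Zariski closure of their union has finitely many irreducible components, which are permuted by $\Gamma$. Each component is contained in a member of the family. So a finite index subgroup preserves a non-zero isotropic subspace $W^*$ of $\Hilb^*$, namely the span of a component.

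The weak limit defines a $\Gamma$-equivariant linear map $\Hilb^*\rightarrow\Hilb$. It preserves the component in $\C^p$ and does not increase the norm of the other component. So it sends $W^*$ injectively to a non-negative subspace, which gives $(*)$.
\end{proof}

Let $\mathcal S$ be the set of operators of $\Hilb^*$ of the form $T=(g_n/t_n)$, where $g_n\in\Gamma$, $t_n\rightarrow+\infty$ and $\|g_n\|/t_n$ is bounded. It contains non-zero elements, and it is stable under products and under multiplication by $\Gamma$ on both sides. Since $\|g^{-1}\|=\|g\|$ in $\op{U}(\Hilb)$, it is also stable under the $Q$-adjoint $T^\dagger=(g_n^{-1}/t_n)$. The image of any $T\in\mathcal S$ is isotropic, because
$$Q(Tv,Tw)=\lim t_n^{-2}Q(v_n,w_n)=0 .$$
So $T$ has rank at most $p$.

Choose $T\in\mathcal S$ of minimal non-zero rank $r$. Let $A$ and $B$ be the images of $T$ and $T^\dagger$, so that $\ker T=B^\perp$ and $\ker T^\dagger=A^\perp$. For $h\in\Gamma$, the rank of $Q$ on $hA\times A$ is the rank of $T^\dagger hT\in\mathcal S$, hence it is $0$ or $r$. So two translates of $A$ are either orthogonal or in perfect duality.

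By Lemma \ref{lem:spread}, there is a sequence $A_1,A_2,\ldots$ of translates of $A$ such that $A_j$ is contained in no isotropic subspace spanned by some of its predecessors. No $p+1$ of the $A_j$ are pairwise orthogonal, since they would span an isotropic subspace of dimension larger than $p$. By Ramsey's theorem, four of them are pairwise in duality. We denote them by $A_x$, where $x$ runs over the four letters $a,a^{-1},b,b^{-1}$.

By Lemma \ref{lem:spread} again, some translate $hB$ is not orthogonal to $B$. Then $S=ThT^\dagger$ is non-zero, so it has rank $r$, image $A$ and kernel $A^\perp$. Multiplying $S$ on both sides by elements of $\Gamma$, we obtain $S_a=(a_n/s_n)$ and $S_b=(b_n/s'_n)$ in $\mathcal S$ such that, with $S_{a^{-1}}=S_a^\dagger$ and $S_{b^{-1}}=S_b^\dagger$,
$$\op{Im}S_x=A_x,\qquad\ker S_x=A_{x^{-1}}^\perp\qquad\text{for each letter }x .$$

\subsection*{Ping-pong}

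If $y\neq x^{-1}$, then $S_x$ is injective on the finite dimensional space $A_y$. So there are $\varepsilon,\delta>0$ such that $\|S_xv\|\geqslant\delta$ whenever $y\neq x^{-1}$, $\|v\|=1$ and $\op{dist}(v,A_y)\leqslant\varepsilon$.

Represent a Hilbert orthonormal basis of $A_x$ by $r$ sequences, and let $A_{x,n}\subset\Hilb$ be the span of their $n$th terms. Set
$$C_{x,n}=\{v\in\Hilb\setminus\{0\};\ \op{dist}(v,A_{x,n})\leqslant\varepsilon\|v\|\}.$$
Write $x_n$ for the element $a_n^{\pm1}$ or $b_n^{\pm1}$ corresponding to the letter $x$. We claim that for almost all $n$,
\begin{gather}\label{eq:pingpong}
y\neq x^{-1},\ v\in C_{y,n}\quad\Longrightarrow\quad x_nv\in C_{x,n}\ \text{ and }\ \|x_nv\|\geqslant2\|v\| .
\end{gather}
If not, there is a pair $(x,y)$ for which we can choose a counterexample $v_n$ of norm one for almost all $n$. The vector $v=(v_n)$ satisfies $\op{dist}(v,A_y)\leqslant\varepsilon$. So $S_xv$ is a vector of $A_x$ of norm at least $\delta$. It follows that $\|x_nv_n\|\rightarrow\infty$ and $\op{dist}(x_nv_n,A_{x,n})/\|x_nv_n\|\rightarrow0$, which contradicts the choice of $v_n$.

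Fix $n$ such that \eqref{eq:pingpong} holds and the four cones are non-empty. Consider a non-empty reduced word in $a_n,b_n$, with rightmost letter $y$. By \eqref{eq:pingpong}, it at least doubles the norm of each vector of $C_{y,n}$, so it is not the identity. Hence $a_n$ and $b_n$ generate a copy of $F_2$ in $\Gamma$, a contradiction. \qed

\section{Proof of Theorem \ref{theo:main} and of its corollaries}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Choose a small closed disc $D$, centred at a point of $\op{supp}\mu$ moved by $g$, such that $g(D)\cap D=\emptyset$ and $\mu(\partial D)=0$. Then $0<\mu(D)\leqslant1/2$, so $1<k\mu(D)<2$ for some integer $k\geqslant3$. Let $v\in\Hilb_k$ be given by Theorem \ref{theo:rep}.

The preimage of $\rho_k(\Gamma)$ in $\op{U}(\Hilb_k)$ is a central extension of a quotient of $\Gamma$, so it does not contain $F_2$. By Theorem \ref{theo:free}, a normal subgroup $\Gamma_0$ of finite index in $\Gamma$ preserves a non-negative subspace $W$ of dimension $p$. Let $K$ be the kernel of the morphism $\Gamma_0\rightarrow\op{PGL}(W)$.

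We claim that $g\notin K$. Suppose that $U_g$ acts on $W$ as a scalar $\la\neq0$, and set $w=U_gv-\bar\la^{-1}v$. For $x\in W$,
$$Q(U_gv,x)=Q(v,U_g^{-1}x)=\bar\la^{-1}Q(v,x),$$
so $w$ is orthogonal to $W$. Since $Q(U_gv,v)=0$, we also have
$$Q(w)=(1+|\la|^{-2})\,Q(v)>0 .$$
Thus $W+\C w$ is a non-negative subspace of dimension $p+1$, which is impossible.

The group $K$ has finitely many conjugates in $\Gamma$. Let $K'$ be their intersection. Then $\Gamma_0/K'$ embeds in a finite power of $\op{PGL}(W)$, so it is a complex linear group. It does not contain $F_2$, hence it is virtually solvable by \cite[Theorem 1]{Ti}. So $\Gamma/K'$ is a virtually solvable quotient in which $g$ survives.

If $\Gamma$ is finitely generated, so is $\Gamma_0/K'$. Finitely generated linear groups are residually finite \cite{Mal}, hence $\Gamma/K'$ is residually finite.
\end{proof}

On the sphere, Theorem \ref{theo:main} remains true when $\Gamma$ contains orientation reversing elements. Such an element survives in $\Z/2\Z$. For the other elements, we apply the theorem to the orientation preserving subgroup, and intersect the kernel obtained with its conjugate in $\Gamma$. Corollary \ref{cor:area} follows, since the area has full support.

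\begin{proof}[Proof of Corollary \ref{cor:simple}]
The group $\Gamma$ has no non-trivial finite or virtually solvable quotient. The atoms of an invariant probability measure have finite orbits, so they are fixed, and so is their closure. We may thus assume that the measure $\mu$ has no atoms.

We may also assume that the surface is closed and oriented. Indeed, we can double it along its boundary and, if necessary, lift the action to the orientation cover by taking the orientation preserving lifts.

The action of $\Gamma$ preserves the orientation. Its image in the mapping class group is trivial, because this group is residually finite \cite{Gro}. The morphisms $\op{Flux}_C$ vanish on $\Gamma$, because $\R/\Z$ is abelian. So $\Gamma$ acts through $\G(\Sigma,\mu)$, and by Theorem \ref{theo:main} it fixes $\op{supp}\mu$ pointwise. The last assertion is the case $\Gamma=[F,F]$.
\end{proof}

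\begin{proof}[Proof of Corollary \ref{cor:amenable}]
Being amenable, $\Gamma$ does not contain $F_2$, and each minimal set $M$ carries an invariant probability measure $\mu$. By minimality, $\op{supp}\mu=M$. If $\mu$ has an atom, then $M$ is a finite orbit, and it is fixed pointwise by a finite index subgroup. Otherwise we apply Theorem \ref{theo:main}.
\end{proof}

\begin{thebibliography}{FrHa2}

\bibitem[AMS]{AMS} H. Abels, G. Margulis, G. Soifer. Semigroups containing proximal linear maps. \emph{Israel J. Math.} 91, 1995.

\bibitem[BrSq]{BrSq} M. Brin, C. Squier. Groups of piecewise linear homeomorphisms of the real line. \emph{Invent. Math.} 79, 1985.

\bibitem[CFP]{CFP} J. Cannon, W. Floyd, W. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math.} 42, 1996.

\bibitem[Ca]{Ca} S. Cantat. Sur les groupes de transformations birationnelles des surfaces. \emph{Ann. of Math.} 174, 2011.

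\bibitem[CaLy]{CaLy} P.-E. Caprace, A. Lytchak. At infinity of finite-dimensional CAT(0) spaces. \emph{Math. Ann.} 346, 2010.

\bibitem[DeMo]{DeMo} P. Deligne, G. D. Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. \emph{Publ. Math. IH\'ES} 63, 1986.

\bibitem[Du]{Du} B. Duchesne. Infinite dimensional non-positively curved symmetric spaces of finite rank. arXiv:1109.0441.

\bibitem[Fa]{Fa} A. Fathi. Structure of the group of homeomorphisms preserving a good measure on a compact manifold. \emph{Ann. Sci. \'Ecole Norm. Sup.} 13, 1980.

\bibitem[FrHa1]{FrHa1} J. Franks, M. Handel. Distortion elements in group actions on surfaces. \emph{Duke Math. J.} 131, 2006.

\bibitem[FrHa2]{FrHa2} J. Franks, M. Handel. Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of $S^2$. arXiv:1204.3961.

\bibitem[GaGh]{GaGh} J.-M. Gambaudo, \'E. Ghys. Commutators and diffeomorphisms of surfaces. \emph{Ergodic Theory Dynam. Systems} 24, 2004.

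\bibitem[GhSe]{GhSe} \'E. Ghys, V. Sergiescu. Sur un groupe remarquable de diff\'eomorphismes du cercle. \emph{Comment. Math. Helv.} 62, 1987.

\bibitem[Gro]{Gro} E. Grossman. On the residual finiteness of certain mapping class groups. \emph{J. London Math. Soc.} 9, 1974.

\bibitem[Gru]{Gru} K. Gruenberg. Residual properties of infinite soluble groups. \emph{Proc. London Math. Soc.} 7, 1957.

\bibitem[HKR]{HKR} S. Hurtado, A. Kocsard, F. Rodriguez Hertz. The Burnside problem for $\op{Diff}_\omega(S^2)$. \emph{Duke Math. J.} 169, 2020.

\bibitem[LeMi]{LeMi} H. Lee, N. Miller. Groups with Property (T) and the Zimmer program. arXiv:2612.17293.

\bibitem[Mal]{Mal} A. Malcev. On isomorphic matrix representations of infinite groups. \emph{Mat. Sbornik} 8, 1940.

\bibitem[Mar]{Mar} G. Margulis. Free subgroups of the homeomorphism group of the circle. \emph{C. R. Acad. Sci. Paris} 331, 2000.

\bibitem[Na]{Na} M. Naimark. On commuting unitary operators in spaces with indefinite metric. \emph{Acta Sci. Math. (Szeged)} 24, 1963.

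\bibitem[OST]{OST} M. Ostrovskii, V. Shulman, L. Turowska. Fixed points of holomorphic transformations of operator balls. \emph{Q. J. Math.} 62, 2011.

\bibitem[Ti]{Ti} J. Tits. Free subgroups in linear groups. \emph{J. Algebra} 20, 1972.

\bibitem[Ve]{Ve} W. Veech. Flat surfaces. \emph{Amer. J. Math.} 115, 1993.

\end{thebibliography}

\end{document}
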